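# Exact optimal transport in nearly linear memory and $\widetilde O(\sqrt N)$ passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how often the cost matrix of a transport problem must be scanned when only a sparse part of it fits in memory. For optimal and partial optimal transport with $N$ sources and targets and polynomially bounded integer data, we compute an exactly optimal plan with $\widetilde O(N)$ bits of memory and $\widetilde O(\sqrt N)$ passes. The best bounds known to us in this memory were $\widetilde O(N)$ passes for weighted problems and $N^{3/4+o(1)}$ passes for unweighted bipartite matching. The method follows a path of largest inscribed ellipsoids. A random perturbation of the constraints makes each ellipsoid depend on few of them, and the inner linear systems are sparse graph Laplacians. More generally, linear programs in $d$ variables are solved in $\widetilde O(\sqrt d)$ passes while $\widetilde O(d)$ constraints are stored. We also prove that general linear programs require $\Omega(d^{1/3})$ passes with any fixed polynomial amount of memory.

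## 1. Introduction

A discrete transport problem with $m$ sources and $n$ targets has $mn$ unknowns, but it has an optimal plan with fewer than $N=m+n$ nonzero entries. The costs can often be recomputed when needed. Many solvers therefore alternate between scanning all pairs and working on a small set of selected pairs.

One example is the method of Hu, Luo and Zhang [10]. Each of its semismooth Newton steps identifies the active pairs and solves a Laplacian system on them by algebraic multigrid. Their analysis gives the outer convergence rate and a two-level multigrid estimate. It bounds neither the total number of Newton steps nor the number of active pairs, and the iterates are $m\times n$ arrays. Multiscale and working-set solvers [15, 19, 21] and linear-memory simplex codes [23] also rely on sparsity. This raises a basic question: *how many scans suffice for an exact solution if only about $N$ pairs can be kept?*

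We first review what is known. The setting is the semi-streaming model, and $\widetilde O$ hides powers of the logarithm of the dimensions and the data.

| Source | Exact problem | Memory | Passes |
|---|---|---|---|
| Clarkson's reweighting [7] | transport | $\widetilde O(N)$ | $\widetilde O(N)$ |
| Liu et al. [14] | weighted bipartite matching | $\widetilde O(N)$ | $\widetilde O(\sqrt{mn})$ |
| Assadi et al. [1] | unweighted bipartite matching | $\widetilde O(N)$ | $N^{3/4+o(1)}$ |
| van den Brand, Song and Weng [5] | minimum-cost flow | $\widetilde O(N^{3/2})$ | $\widetilde O(\sqrt N)$ |
| **Theorem 1.1** | transport, weighted bipartite matching | $\widetilde O(N)$ | $\widetilde O(\sqrt N)$ |

For additive error $\varepsilon$ on normalized costs, $\widetilde O(1/\varepsilon)$ passes suffice [1]. Directed reachability is a special case of bipartite matching, and the best bound known to us for it is $N^{1/2+o(1)}$ passes (see [1, 11]). The known lower bounds for these graph problems are only about logarithmic [9].

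For linear programs in $d$ variables, Clarkson's method stores $\widetilde O(d)$ constraints and needs $\widetilde O(d)$ passes; see [2, 6] for streaming versions and for lower bounds in low dimension. The Lee–Sidford barrier [13] gives $\widetilde O(\sqrt d)$ passes [14], but that implementation stores dense $d\times d$ matrices. For transport, these are as large as the cost matrix.

### 1.1. Main results

We obtain the pass count of the Lee–Sidford method with the storage of Clarkson's.

**Theorem 1.1.** *Consider the optimal or partial optimal transport problem (2.1), with integer costs and masses at most $U$. A randomized polynomial-time algorithm computes an optimal plan, or detects infeasibility, using*
$$O\big(\sqrt N\log^2(NU)\big)\ \text{passes}\qquad\text{and}\qquad O\big(N\log^4(NU)\big)\ \text{bits of memory}.$$
*It never gives a wrong answer, and it reports failure with probability at most $1/(NU)$. The same holds for maximum-weight bipartite matching and $b$-matching.*

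Any polynomial improvement of the pass count would also improve the bound for directed reachability quoted above. Theorem 1.1 follows from a result on general linear programs.

**Theorem 1.2.** *Consider the linear program (2.3), with $d$ variables and bit length $B$. A randomized polynomial-time algorithm makes $O(\sqrt d\,B^2)$ passes and stores $O(dB^3)$ constraints at any time. It returns a feasible point $\tilde x$ and a set $\mathcal A$ of $O(dB^3)$ constraints such that*
$$b^\top\tilde x\le \mathrm{OPT}(\mathcal E)\le\mathrm{OPT}(\mathcal A)\le b^\top\tilde x+2^{-B},$$
*unless it reports failure, which has probability at most $2^{-B}$. Its remaining memory is $O(dB^4)$ bits plus the workspace for solving linear systems built from the stored constraints.*

For general programs, the pass count must be polynomial in $d$.

**Theorem 1.3.** *Fix an integer $c\ge1$. For infinitely many $d$ there is a family of programs (2.3) with $B=O(\log d)$ that has the following property. Every randomized algorithm with $d^c$ bits of memory that finds the optimal value to within $\pm1$, with probability at least $2/3$, makes $\Omega(d^{1/3})$ passes. The implied constants depend only on $c$.*

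The upper bounds rest on two facts about an ellipsoid inscribed in the feasible polytope, chosen to balance its volume against the objective.

- The ellipsoid changes little when the objective is scaled by $1+\widetilde O(d^{-1/2})$. Hence the next ellipsoid is determined *exactly* by the constraints that nearly touch the current one.
- If each constraint is given a random factor in $[1,2]$ with a geometric tail, then only $\widetilde O(d)$ constraints nearly touch. This holds simultaneously along the whole path.

Several ingredients come from earlier work. Inscribed ellipsoids and determinant barriers are classical [12, 20], and their use for $\sqrt d$-step path following is due to Lee and Sidford [13]. The random factors resemble the exponential shifts of Miller, Peng and Xu [16]. The counting argument is in the spirit of Clarkson's sampling lemma [7]. The exponent in Theorem 1.3 arises as in Nemirovski's bound for parallel convex optimization [17].

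The results concern passes and memory. The running time is a large polynomial, which we do not optimize. The entrywise capacities and the quadratic term allowed in [10] are not covered.

### 1.2. Outline

Section 2 puts the problems in a common form. Section 3 presents the method and proves its stability, and Section 4 bounds the number of stored constraints. Section 5 treats the inner problem and its Laplacian structure. Theorems 1.1 and 1.2 are proved in Section 6, and Theorem 1.3 in Section 7. Section 8 concludes.

## 2. Problem Setting

### 2.1. Transport-like problems

We are given admissible pairs $E\subset[m]\times[n]$, integer costs $C_{ij}\in[0,U]$, integer masses $\mu_i,\nu_j\in[0,U]$, and an integer $0\le a\le\min\{\mathbf 1^\top\mu,\mathbf 1^\top\nu\}$. All plans $X\ge0$ are supported on $E$. The partial transport problem is
$$\min\ \langle C,X\rangle\quad\text{s.t.}\quad X\mathbf 1\le\mu,\quad X^\top\mathbf 1\le\nu,\quad \mathbf 1^\top X\mathbf 1=a. \tag{2.1}$$
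The case $a=\mathbf 1^\top\mu=\mathbf 1^\top\nu$ is classical optimal transport. A *pass* presents the admissible pairs and their costs in an arbitrary order.

The $b$-matching problem with positive integer profits $P_{ij}$ is
$$\pi(E)=\max\{\langle P,X\rangle:\ X\mathbf 1\le\mu,\ X^\top\mathbf 1\le\nu\}. \tag{2.2}$$

Problem (2.1) reduces to (2.2) as follows. Add a row of mass $\mathbf 1^\top\nu-a$ and a column of mass $\mathbf 1^\top\mu-a$. Join them at zero cost to all original columns and rows, respectively, but not to each other. Plans that ship all the mass then correspond to feasible points of (2.1).

Now put $P_{ij}=(N+2)U+1-C_{ij}$. An augmenting path has fewer than $N+2$ pairs, so every augmentation increases the profit. An optimal $b$-matching therefore ships as much mass as possible, and does so at least cost.

### 2.2. A general linear program

Let $\mathcal E$ index constraints $a_e^\top x\le c_e$ on $x\in\mathbb R^d$. A subset $\mathcal E_0$, always kept in memory, consists of the $2d$ bounds $0\le x_i\le R$, where $R\ge1$. The other constraints are streamed and satisfy $a_e\ne0$ and $c_e\ge1$. For $\mathcal E_0\subset\mathcal A\subset\mathcal E$, set
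$$\mathrm{OPT}(\mathcal A)=\max\{b^\top x:\ a_e^\top x\le c_e\ \text{ for all } e\in\mathcal A\}. \tag{2.3}$$
The program to be solved is the one with $\mathcal A=\mathcal E$. All data are integers of absolute value at most $2^B$. The constraints carry distinct $B$-bit labels, so $|\mathcal E|\le2^B$. Higher accuracy is obtained by increasing $B$.

To put (2.2) in this form, take one variable for each row and column, $b=(\mu,\nu)$ and $R=\max P_{ij}+1$. The streamed constraints are
$$x_i+x_j\le 2R-P_{ij},\qquad (i,j)\in E. \tag{2.4}$$
The substitution $z=R\mathbf 1-x$ gives the dual of (2.2), together with the harmless bound $z\le R\mathbf 1$. Hence, if $E_{\mathcal A}$ denotes the pairs in $\mathcal A$,
$$\mathrm{OPT}(\mathcal A)=R\,\mathbf 1^\top b-\pi(E_{\mathcal A}). \tag{2.5}$$
This value is an integer by total unimodularity. Here $d\le N+2$, and we may take $B=\Theta(\log(NU))$.

We write $s_e(x)=c_e-a_e^\top x$ and $\|z\|_M^2=z^\top Mz$. The function $\omega(u)=u-1-\log u$ satisfies
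$$\omega(u)\ge\frac{(u-1)^2}{2\max\{1,u\}}\qquad(u>0). \tag{2.6}$$

## 3. A Sparse Path-Following Method

### 3.1. Randomly weighted centers

Let $\kappa=O(dB^3)$ be an even integer, fixed in Section 4. Choose a random polynomial of degree less than $\kappa$ over $\mathbb F_{2^B}$. For a streamed constraint $e$, let $h_e$ be the number of leading zero bits of the polynomial's value at the label of $e$. The variables $h_e$ are $\kappa$-wise independent, and $\Pr(h_e\ge j)=2^{-j}$ for $0\le j\le B$. Put
$$\beta=1+\frac1{2B},\qquad \gamma_e=\beta^{h_e}\in[1,2],$$
and let $\gamma_e=1$ on $\mathcal E_0$. These factors stay fixed throughout.

For weights $w\ge0$, define
$$M(x,w)=\sum_e w_e\gamma_e\frac{a_ea_e^\top}{s_e(x)^2},\qquad \ell_e(x,w)=\gamma_e\frac{a_e^\top M(x,w)^{-1}a_e}{s_e(x)^2}.$$

**Definition 3.1.** Let $g\in\mathbb R^d$. A pair $(x,w)$ is a *$g$-center for $\mathcal A$* if $s_e(x)>0$ on $\mathcal A$, $w\ge0$ is supported on $\mathcal A$, $M(x,w)\succ0$, and
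$$\ell_e(x,w)\le1\ \ (e\in\mathcal A),\qquad \ell_e(x,w)=1\ \text{ if }w_e>0,\qquad \sum_e w_e\frac{a_e}{s_e(x)}=g. \tag{3.1}$$

There is an explicit starting center. Let $\sigma=2^{-B}/(4d)$ and $x^0=\sigma\mathbf 1$. Let $w^0$ equal one on the $d$ lower bounds and zero elsewhere. Then $M(x^0,w^0)=\sigma^{-2}I$, and the lower bounds have $\ell_e=1$. Every other constraint has $\sigma\|a_e\|_1\le1/4$ and $s_e(x^0)\ge3/4$, so $\ell_e<1$. Thus $(x^0,w^0)$ is a $(-\sigma^{-1}\mathbf 1)$-center for $\mathcal E$.

**Lemma 3.2.** *A $g$-center for $\mathcal A$ exists for every $g$ and every $\mathcal A\supset\mathcal E_0$. Each center, with $M=M(x,w)$, satisfies*
$$\sum_ew_e=d,\qquad \|g\|_{M^{-1}}\le\sqrt d,\qquad (M^{-1})_{ii}\le R^2. \tag{3.2}$$

*Proof.* Maximize $g^\top x+\log\det Y$ over $x$ and symmetric $Y\succ0$, subject to $\sqrt{\gamma_e}\,\|Ya_e\|\le s_e(x)$ for $e\in\mathcal A$. This convex program has a bounded feasible set, and $(x^0,\epsilon I)$ is strictly feasible for small $\epsilon$. It therefore has a solution with multipliers $y_e\ge0$.

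Put $w_e=y_es_e(x)$. Stationarity in $x$ is the last equation of (3.1). Stationarity in $Y$, with complementary slackness, reads $YM+MY=2Y^{-1}$. The map $Z\mapsto YZ+ZY$ is injective, so $M=Y^{-2}$. The rest of (3.1) follows.

For any center, $\sum_e w_e=\sum_e w_e\ell_e=\operatorname{tr}(M^{-1}M)=d$. Cauchy–Schwarz and $\gamma_e\ge1$ then give $g^\top z\le\sqrt d\,\|z\|_M$ for all $z$. Finally, $\ell_e\le1$ for the bound $x_i\ge0$ gives $(M^{-1})_{ii}\le x_i^2\le R^2$. ∎

### 3.2. The algorithm

Set
$$\eta=\frac1{200B},\qquad \delta=\frac{\eta}{3\lceil\sqrt d\,\rceil},\qquad t_{\min}=\frac{\eta}{3dR(2^B+1)},\qquad t_{\max}=2^{B+1}d.$$
The objectives $g_0,\dots,g_K$ come in two phases:

- first $g=-t\mathbf 1$, with $t$ decreasing from $\sigma^{-1}$ to $t_{\min}$;
- then $g=tb$, with $t$ increasing from $t_{\min}$ to $t_{\max}$.

Consecutive values of $t$ in a phase satisfy $|t'/t-1|\le\delta$. We can choose them with $O(B)$ bits each and with $K=O(B/\delta)=O(\sqrt d\,B^2)$.

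By (3.2), the matrix $M$ of any $g_k$-center satisfies
$$\|g_{k+1}-g_k\|_{M^{-1}}\le\eta/3. \tag{3.3}$$
Within a phase this follows from $\|g_k\|_{M^{-1}}\le\sqrt d$. At the change of phase it follows from $\|z\|_{M^{-1}}\le R\|z\|_1$.

Call $(x',w')$ *close* to a center $(x,w)$ with matrix $M$ if
$$\|x'-x\|_M\le3\eta,\qquad e^{-10\eta}M\preceq M(x',w')\preceq e^{10\eta}M.$$
Suppose that the center is a center for $\mathcal E$. Then $|a_e^\top(x'-x)|\le s_e(x)\|x'-x\|_M$ for every $e$, because $\ell_e\le1\le\gamma_e$. So closeness implies
$$\Big|\frac{s_e(x')}{s_e(x)}-1\Big|\le3\eta,\qquad e^{-17\eta}\le\frac{\ell_e(x',w')}{\ell_e(x,w)}\le e^{17\eta}\qquad\text{for all }e\in\mathcal E. \tag{3.4}$$

> **Algorithm 1.** Start with $(\tilde x,\tilde w)=(x^0,w^0)$. For $k=0,\dots,K-1$:
>
> 1. In one pass, compute each $\ell_e(\tilde x,\tilde w)$ to within a factor $e^{\pm\eta}$. Let $\mathcal A$ consist of $\mathcal E_0$ and the constraints whose computed value is at least $e^{-35\eta}$. Report failure if $|\mathcal A|$ exceeds $2d+264\kappa$.
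> 2. Using only stored constraints, replace $(\tilde x,\tilde w)$ by a pair that is close to a $g_{k+1}$-center for $\mathcal A$, with $\tilde w$ supported on $\mathcal A$. Discard all other constraints.
>
> Return $\tilde x$ and the last set $\mathcal A$.

Step 2 is implemented in Section 5.

### 3.3. Stability of the centers

Let $\mathcal W_{\mathcal A}$ be the set of nonnegative weights supported on $\mathcal A$ with sum $d$. Define
$$\Phi_g(x,w)=\tfrac12\log\det M(x,w)-g^\top x.$$
This function is concave in $w$. By the Cauchy–Binet formula, $\log\det M(x,w)$ is a log-sum-exp of functions of the form $\text{const}-2\sum_{e\in S}\log s_e(x)$. Hence $\Phi_g$ is convex in $x$.

**Lemma 3.3.** *Let $(x,w)$ be a $g$-center for $\mathcal A$ with matrix $M$. Let $x'$ have positive slacks on $\mathcal A$, and let $w'\in\mathcal W_{\mathcal A}$. Then*
$$\Phi_g(x,w')\le\Phi_g(x,w)\le\Phi_g(x',w). \tag{3.5}$$
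*Moreover, $\Gamma=\Phi_g(x',w)-\Phi_g(x,w')$ and $\Delta=\|x'-x\|_M$ satisfy*
$$\Delta^2\le4(1+\Delta)\Gamma. \tag{3.6}$$
*If $\Gamma\le\eta^2$, then $(x',w')$ is close to $(x,w)$.*

*Proof.* Put $\rho_e=s_e(x')/s_e(x)$ and $u_e=\sqrt{\gamma_e}\,M^{-1/2}a_e/s_e(x)$. Then $\sum_e w_eu_eu_e^\top=I$, and $\|u_e\|=1$ on the support of $w$.

By Cauchy–Binet, the function $z\mapsto\log\det\sum_e e^{z_e}w_eu_eu_e^\top$ is convex. It vanishes at $z=0$ and has gradient $w$ there. Evaluating at $z_e=-2\log\rho_e$ gives
$$\tfrac12\log\det M(x',w)-\tfrac12\log\det M\ge-\sum_ew_e\log\rho_e.$$
By (3.1), $-g^\top(x'-x)=\sum_ew_e(\rho_e-1)$. Therefore
$$\Phi_g(x',w)-\Phi_g(x,w)\ge\sum_ew_e\,\omega(\rho_e). \tag{3.7}$$

Let $\lambda_i$ be the eigenvalues of $M^{-1}M(x,w')$. Their sum is $\sum_ew'_e\ell_e(x,w)\le d$. Hence, with $\omega(0)=\infty$,
$$\Phi_g(x,w)-\Phi_g(x,w')=-\tfrac12\sum_i\log\lambda_i\ge\tfrac12\sum_i\omega(\lambda_i). \tag{3.8}$$
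This proves (3.5).

For $e\in\mathcal A$ we have $|\rho_e-1|\le\Delta$, since $\ell_e\le1\le\gamma_e$. By (2.6) and (3.7),
$$\Delta^2=\sum_ew_e\gamma_e(\rho_e-1)^2\le4(1+\Delta)\sum_ew_e\,\omega(\rho_e)\le4(1+\Delta)\Gamma.$$

If $\Gamma\le\eta^2$, this gives $\Delta\le3\eta$. In the same way, (2.6) and (3.8) give $|\lambda_i-1|\le3\eta$. Passing from $M(x,w')$ to $M(x',w')$ multiplies the term indexed by $e$ by $\rho_e^{-2}$, where $|\rho_e-1|\le3\eta$. The bounds on $M(x',w')$ follow. ∎

The next lemma shows that one pass finds every constraint needed for the next center.

**Lemma 3.4.** *Let $(\tilde x,\tilde w)$ be close to a $g_k$-center $(x,w)$ for $\mathcal E$, and let $\mathcal A$ be the set formed in Step 1. Then:*

1. *$\mathcal A$ contains the support of $w$, and $\ell_e(x,w)\ge\beta^{-1}$ for all $e\in\mathcal A\setminus\mathcal E_0$.*
2. *Every $g_{k+1}$-center $(x',w')$ for $\mathcal A$ is close to $(x,w)$ and is a $g_{k+1}$-center for $\mathcal E$.*

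*Proof.* By (3.4), constraints outside $\mathcal A$ have $\ell_e(x,w)<e^{-17\eta}$, and so $w_e=0$ for them. Constraints in $\mathcal A\setminus\mathcal E_0$ have $\ell_e(x,w)\ge e^{-53\eta}\ge\beta^{-1}$. This proves the first claim and shows that $(x,w)$ is a $g_k$-center for $\mathcal A$.

Applying (3.5) to the center $(x',w')$ gives $\Phi_{g_{k+1}}(x',w)\le\Phi_{g_{k+1}}(x,w')$. With $\Delta=\|x'-x\|_{M(x,w)}$, it follows from (3.3) that
$$\Gamma:=\Phi_{g_k}(x',w)-\Phi_{g_k}(x,w')\le(g_{k+1}-g_k)^\top(x'-x)\le\eta\Delta/3.$$
Now (3.6) gives $\Delta\le\frac43\eta(1+\Delta)$. Hence $\Delta\le3\eta$ and $\Gamma\le\eta^2$, and Lemma 3.3 shows that $(x',w')$ is close to $(x,w)$.

By (3.4), every $e\notin\mathcal A$ then has $s_e(x')>0$ and $\ell_e(x',w')<1$. So (3.1) holds on all of $\mathcal E$. ∎

## 4. Size of the Working Set

The centers depend on the random factors, so we need an estimate that is uniform over all possible centers. We first bound their magnitudes.

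**Lemma 4.1.** *For any factors $\gamma_e\in[1,2]$ and any $k$, a $g_k$-center for $\mathcal E$ has all its slacks, and all eigenvalues of its matrix $M$, in $[2^{-O(B)},2^{O(B)}]$.*

*Proof.* The slacks are bounded above because $x\in[0,R]^d$. By (3.2), $M\succeq I/(dR^2)$. By (3.1),
$$\sum_ew_e\frac{s_e(x^0)}{s_e(x)}=d+g_k^\top(x-x^0)\le2^{O(B)}.$$
Since $s_e(x^0)\ge\sigma$, we get $\sum_ew_e/s_e(x)\le2^{O(B)}$.

Let $\Lambda$ be the largest eigenvalue of $M$. The inequality $\ell_e\le1$ gives $\|a_e\|/s_e(x)\le\sqrt\Lambda$. Thus
$$\Lambda\le\operatorname{tr}M\le2\sqrt\Lambda\sum_e\frac{w_e\|a_e\|}{s_e(x)}\le2^{O(B)}\sqrt\Lambda.$$
This bounds $\Lambda$. Finally, $s_e(x)\ge\Lambda^{-1/2}$, because $a_e$ is a nonzero integer vector. ∎

We use two published results.

- **Sparsification [3].** A sum of positive semidefinite rank-one $d\times d$ matrices can be approximated within factors $1\pm\epsilon$, in the semidefinite order, by a nonnegative combination of $O(d/\epsilon^2)$ of its terms.
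- **Limited independence [4, Lemma 2.3].** If $Z$ is a sum of $\kappa$-wise independent variables in $[0,1]$ and $\kappa\ge4$ is even, then for $A>0$,
$$\Pr(|Z-\mathbb EZ|\ge A)\le8\Big(\frac{\kappa\,\mathbb EZ+\kappa^2}{A^2}\Big)^{\kappa/2}. \tag{4.1}$$

**Lemma 4.2.** *There is a choice $\kappa=O(dB^3)$ for which the following holds with probability at least $1-2^{-B}$. For every $k$ and every $g_k$-center for $\mathcal E$, at most $264\kappa$ streamed constraints have $\ell_e\ge\beta^{-1}$.*

*Proof.* We first discretize the centers. Given a center $(x,w)$, sparsify its matrix $M$ with $\epsilon=1/(100B)$. The result is a nonnegative combination of $O(dB^2)$ matrices $a_ea_e^\top$. By Lemma 4.1, its coefficients are at most $2^{O(B)}$.

Round these coefficients and the coordinates of $x$ to a grid of width $2^{-O(B)}$, obtaining $\hat M$ and $\hat x$. By Lemma 4.1 again, the grid can be chosen so fine that
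$$q_e:=\frac{a_e^\top\hat M^{-1}a_e}{s_e(\hat x)^2}\qquad\text{satisfies}\qquad \beta^{-1}\ell_e\le\gamma_eq_e\le\beta\ell_e\quad\text{for all }e. \tag{4.2}$$
The pair $(\hat x,\hat M)$ is described by $O(dB^3)$ bits. So the vector $q$ belongs to a family $\mathcal Q$ of size $2^{O(dB^3)}$ that does not depend on the random factors. Take an even $\kappa\ge\log_2|\mathcal Q|+B+3$.

Fix $q\in\mathcal Q$. For each streamed constraint, let $j_e$ be the least integer $j\ge0$ with $\beta^jq_e\ge\beta^{-2}$. Define
$$Z=\#\{e:h_e\ge j_e\},\qquad V=\#\{e:h_e\ge j_e+4\}.$$
The distribution of $h_e$ gives
$$\Pr(h_e\ge j_e)\le16\Pr(h_e\ge j_e+4)+16\cdot2^{-B},$$
so $\mathbb EZ\le16\,\mathbb EV+16$. There are two cases.

- If $\mathbb EV\ge8\kappa$, then (4.1) with $A=\mathbb EV$ gives $\Pr(V=0)\le8\cdot2^{-\kappa}$.
- Otherwise $\mathbb EZ\le132\kappa$, and (4.1) with $A=132\kappa$ gives $\Pr(Z>264\kappa)\le8\cdot2^{-\kappa}$.

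By a union bound, with probability at least $1-2^{-B}$ no $q\in\mathcal Q$ has both $V=0$ and $Z>264\kappa$.

Now let $q$ come from a center. If $h_e\ge j_e+4$, then $\gamma_eq_e\ge\beta^2$, and (4.2) gives $\ell_e\ge\beta>1$. This is impossible, so $V=0$ and hence $Z\le264\kappa$. Finally, $\ell_e\ge\beta^{-1}$ implies $\gamma_eq_e\ge\beta^{-2}$, so every such $e$ is counted by $Z$. ∎

## 5. The Inner Problem

### 5.1. A saddle-point iteration

Step 2 needs only inverse-polynomial accuracy in a well-scaled neighborhood, so a first-order method suffices.

**Lemma 5.1.** *Under the hypotheses of Lemma 3.4, Step 2 can be carried out in polynomial time. It stores $O(|\mathcal A|)$ numbers of $O(B)$ bits in addition to the previous iterate. It solves linear systems with $M(\tilde x,\tilde w)$ and with matrices $M(z,v)$, $v\in\mathcal W_{\mathcal A}$, to relative accuracy $2^{-O(B)}$.*

*Proof.* Write $\Phi=\Phi_{g_{k+1}}$, $\tilde M=M(\tilde x,\tilde w)$ and $\xi=\eta^2/(2d)$. Define
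$$\mathcal Z=\{z:\|z-\tilde x\|_{\tilde M}\le\tfrac14\},\qquad \mathcal V=\{v\in\mathcal W_{\mathcal A}:v_e\ge\xi d/|\mathcal A|\text{ for all }e\in\mathcal A\}.$$
Let $(x',w')$ be a $g_{k+1}$-center for $\mathcal A$. Both $x'$ and $\tilde x$ are within $3\eta$ of $x$ in the norm of $M(x,w)$, so $x'\in\mathcal Z$. By (3.4), all slacks on $\mathcal Z$ are within a constant factor of the slacks at $x$.

*Gradient bounds.* For $v\in\mathcal V$ we have $v\ge\xi w/|\mathcal A|$, since $w$ is supported on $\mathcal A$ and $w_e\le d$. Hence, on $\mathcal Z\times\mathcal V$,
$$\frac{\partial\Phi}{\partial v_e}=\tfrac12\ell_e(z,v)=O(|\mathcal A|/\xi).$$
Also,
$$\nabla_z\Phi=\sum_ev_e\ell_e(z,v)\frac{a_e}{s_e(z)}-g_{k+1}.$$
This vector has $\tilde M^{-1}$-norm $O(d)$. Indeed, $\sum_ev_e\ell_e(z,v)=d$, each $a_e/s_e(z)$ has norm $O(1)$, and $g_{k+1}$ has norm $O(\sqrt d)$. Use the $\tilde M$-norm for $z$ and the Euclidean norm for $v$. Then the diameter $D$ of $\mathcal Z\times\mathcal V$ and the gradient bound $G$ are polynomial in $|\mathcal A|$ and $B$.

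*The iteration.* Run simultaneous projected gradient descent in $z$ and ascent in $v$, with step size $\tau\le1$. Projection onto $\mathcal Z$ is radial scaling, and projection onto $\mathcal V$ is done by sorting. Allow an error $\zeta\le1$ in each gradient and in rounding each iterate $p_j=(z_j,v_j)$ within $\mathcal Z\times\mathcal V$.

Projections are nonexpansive and $\Phi$ is convex–concave. Therefore, for every $p=(z,v)\in\mathcal Z\times\mathcal V$,
$$2\tau\big(\Phi(z_j,v)-\Phi(z,v_j)\big)\le\|p_j-p\|^2-\|p_{j+1}-p\|^2+O\big(\tau^2(G+1)^2+(D+1)\zeta\big).$$
Sum over $j$, and take $\tau$ and $\zeta$ inverse-polynomially small. After polynomially many steps, the rounded averages $(\bar z,\bar v)$ satisfy
$$\Phi(\bar z,v)-\Phi(z,\bar v)\le\eta^2/2\qquad\text{for all }(z,v)\in\mathcal Z\times\mathcal V.$$

*Closeness.* Take $z=x'$ and $v=(1-\xi)w'+(\xi d/|\mathcal A|)\mathbf 1_{\mathcal A}$. Then
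$$\Phi(\bar z,v)\ge\Phi(\bar z,w')+\tfrac d2\log(1-\xi)\ge\Phi(\bar z,w')-\eta^2/2.$$
Hence $\Phi(\bar z,w')-\Phi(x',\bar v)\le\eta^2$. By Lemma 3.3, $(\bar z,\bar v)$ is close to $(x',w')$.

*Precision.* By Lemma 4.1 and the lower bound on $v$, all slacks, weights and eigenvalues involved lie in $[2^{-O(B)},2^{O(B)}]$. So $O(B)$-bit arithmetic attains the error $\zeta$. A gradient requires $|\mathcal A|+1$ linear solves, performed one at a time. ∎

### 5.2. An equivalent graph Laplacian

For the constraints (2.4), every matrix above has the form
$$M=\operatorname{diag}(p)+\sum_{(i,j)}r_{ij}(\mathbf e_i+\mathbf e_j)(\mathbf e_i+\mathbf e_j)^\top,\qquad p>0,\quad r_{ij}>0,$$
where the sum runs over stored pairs. This is the structure of the Newton matrices in [10]. As observed there, changing the sign of the column variables turns the sum into a graph Laplacian. The diagonal part corresponds to edges to a grounded vertex.

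**Lemma 5.2.** *If the resulting graph has $A$ edges, each required system can be solved in polynomial time with $O(AB)$ bits of memory.*

*Proof.* Let $L$ be the grounded Laplacian, and let $L_T$ be that of a maximum-weight spanning tree. The tree path of an edge has at most $d$ edges, each at least as heavy as the edge itself. Cauchy–Schwarz along these paths gives $L_T\preceq L\preceq Ad\,L_T$.

Richardson's iteration with preconditioner $L_T$ and step $1/(Ad)$ therefore contracts by a factor $1-1/(Ad)$ in the $L$-norm. It reaches the required accuracy in $O(AdB)$ steps. A solve with $L_T$ consists of subtree sums, one division per edge, and sums along paths from the root.

All weights lie in $[2^{-O(B)},2^{O(B)}]$, and the contraction keeps the accumulated rounding error within a factor $Ad$ of the error of one step. So $O(B)$ bits per number suffice. ∎

## 6. Convergence and Complexity

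**Proof of Theorem 1.2.** Initially $(\tilde x,\tilde w)$ is a $g_0$-center for $\mathcal E$. By Lemmas 3.4 and 5.1 and induction, after $k$ iterations it is close to a $g_k$-center for $\mathcal E$. The errors do not accumulate, because each restricted problem has an exact center of the full problem as its solution.

By Lemma 3.4(1) and Lemma 4.2, the algorithm reports failure with probability at most $2^{-B}$. It makes $K=O(\sqrt d\,B^2)$ passes, with one linear solve per constraint in each pass. It holds at most two working sets at a time, each of size $O(dB^3)$. The random polynomial and the iterates take $O(dB^4)$ bits.

Let $(x,w)$ be the final center, with objective $g_K=t_{\max}b$. Its weights are supported on the returned set $\mathcal A$. By (3.1), the numbers $y_e=w_e/(t_{\max}s_e(x))$ satisfy
$$y\ge0,\qquad \sum_ey_ea_e=b,\qquad \sum_ey_ec_e-b^\top x=\frac d{t_{\max}}.$$
Weak duality gives $\mathrm{OPT}(\mathcal A)\le b^\top x+d/t_{\max}$.

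The point $\tilde x$ is feasible by (3.4). By (3.2), $|b^\top(\tilde x-x)|\le3\eta\sqrt d/t_{\max}$. Consequently,
$$\mathrm{OPT}(\mathcal A)-b^\top\tilde x\le2d/t_{\max}=2^{-B}.\qquad∎$$

**Proof of Theorem 1.1.** Reduce the problem to (2.2), and apply Theorem 1.2 to the constraints (2.4). A stored pair takes $O(B)$ bits. By Lemma 5.2, the total memory is $O(NB^4)$ bits.

By (2.5), the returned set satisfies $0\le\pi(E)-\pi(E_{\mathcal A})\le2^{-B}<1$. Both values are integers, so they are equal.

It remains to solve (2.2) on the stored pairs. The capacity-scaling algorithm [8] does this exactly, in polynomial time and with $O(|\mathcal A|)$ numbers of $O(B)$ bits. The resulting plan is optimal for the full problem. ∎

## 7. A Lower Bound for General Programs

In the $k$-step pointer-chasing problem, Alice holds $f_A:[L]\to[L]$ and Bob holds $f_B:[L]\to[L]$. Starting from a fixed $j_0$, let $j_i=f_i(j_{i-1})$, where $f_i=f_A$ for odd $i$ and $f_i=f_B$ for even $i$. The players must find the parity of $j_k$.

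We use the following result of Yehudayoff [22], which sharpens one of Nisan and Wigderson [18]. A randomized protocol with at most $k-2$ messages and error at most $1/3$ must exchange $\Omega(L/k-k\log L)$ bits.

**Proof of Theorem 1.3.** Let $r=3c+2$, let $q$ be a large prime, and set $L=q^{r+1}$ and $k=\lfloor q/(2r)\rfloor-1$. Let $S_1,\dots,S_L\subset\mathbb F_q^2$ be the graphs of the polynomials of degree at most $r$. Each has $q$ points, and any two share at most $r$ points.

The variables are $x_0,\dots,x_k\in[0,1]^{\mathbb F_q^2}$ and $z\in[0,1]$. Thus $d=(k+1)q^2+1\le q^3$ and $k=\Theta(d^{1/3})$. Write $x_i(S)$ for the sum of the entries of $x_i$ on $S$. Consider the program
$$\begin{aligned}\max\quad&x_0(S_{j_0})-qz\\ \text{s.t.}\quad&x_{i-1}(S_j)-x_i(S_{f_i(j)})\le r&&(1\le i\le k,\ j\in[L]),\\ &x_k(S_j)-qz\le r&&(j\in[L]\text{ odd}).\end{aligned}$$
It has the form (2.3) with $B=O(\log d)$, and each constraint is known to at least one player.

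Suppose that $j_k$ is even. Let $x_i$ be the indicator vector of $S_{j_i}$, and let $z=0$. The constraints along the pointer path have left side zero. Every other left side is at most $r$, by the intersection property. So the optimum is at least $q$.

Suppose that $j_k$ is odd. Add the $k$ constraints along the pointer path and the last constraint with $j=j_k$. The sum shows that the optimum is at most $(k+1)r\le q/2$.

An estimate within $\pm1$ therefore determines the parity. An algorithm with $p$ passes and $S$ bits gives a protocol with at most $2p$ messages of $S$ bits each. If $2p\le k-2$, then
$$S=\Omega(L/k^2-\log L)=\Omega(q^{3c+1}),$$
which exceeds $d^c$ for large $q$. Hence $p>(k-2)/2=\Omega(d^{1/3})$. ∎

## 8. Conclusion

Optimal and partial optimal transport can be solved exactly with $\widetilde O(\sqrt N)$ scans of the costs, while $\widetilde O(N)$ pairs are kept and all linear systems are sparse graph Laplacians. For general linear programs with polynomial memory, the pass complexity lies between $d^{1/3}$ and $d^{1/2}$, up to logarithmic factors.

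Three questions remain open. The first is to close this gap. The second is whether transport admits polynomially fewer than $\sqrt N$ passes, since Theorem 1.3 does not apply to it. The third is to handle entrywise capacities, for which optimal plans may be dense.
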